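\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\m}{\mathfrak m}\newcommand{\n}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}\newcommand{\ft}{\mathfrak t}
\newcommand{\sH}{\mathsf H}\newcommand{\sX}{\mathsf X}\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}\DeclareMathOperator{\cok}{cok}
\DeclareMathOperator{\soc}{soc}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\add}{add}
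\DeclareMathOperator{\IC}{IC}\DeclareMathOperator{\Ss}{SS}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[Integrals and derivatives over the reals]{Parabolic inductions in $\GL_n(\R)$ and preprojective algebras of type $D$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ and $\sigma$ be irreducible representations of real general linear groups. Suppose that $\sigma$ is rigid, a condition satisfied by all finite-dimensional representations and by all twists of unitary representations by characters. We determine the socles of $\pi\times\sigma$ and $\sigma\times\pi$, decide when these representations are irreducible, and compute the pole orders of the intertwining operators between them. We also find the quotients of the form $\tau\boxtimes\sigma$ of a Jacquet module of $\pi$. Each answer is given by linear algebra on Langlands parameters. The underlying reason is that the irreducible representations of the groups $\GL_n(\R)$ multiply like dual canonical basis vectors of type $D$. As applications, we obtain explicit irreducibility criteria for products of two Speh representations, of two finite-dimensional representations, and of a character of $\R^\times$ with any irreducible representation.
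\end{abstract}
\maketitle

\section{Introduction}

Let $\pi$ and $\sigma$ be irreducible representations of general linear groups over a local field. Two basic problems are to decide whether the normalized parabolic induction $\pi\times\sigma$ is irreducible, and to find its irreducible subrepresentations. Over non-Archimedean fields there is now an extensive theory. Building on work of Jantzen, M\'inguez and Lapid--M\'inguez \cite{LM16}, Chan and Pattanayak \cite{CP} gave algorithms for essentially square-integrable $\sigma$. Lapid and M\'inguez \cite{LM25} conjectured a general answer in terms of the preprojective algebra of type $A$, and Droschl \cite{Dr} has proved it when one factor is rigid. The functor of Chan--Wong \cite{CW} connects this theory with $\GL_n(\C)$.

For $\GL_n(\R)$, the results known to us concern particular families. These include products of essentially square-integrable representations \cite{Sp}, unitary induction \cite{Vo86}, Speh representations \cite{MW}, and products of two characters \cite{HL,Go}. In \cite[Introduction]{CP} it is suggested that the functor of Ciubotaru--Trapa \cite{CT} might give access to the real case, but this functor annihilates many irreducible representations. In this article we solve both problems over $\R$ for arbitrary $\pi$ and all rigid $\sigma$. The answer involves type $D$ in place of type $A$.

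\subsection{Notion of parameters}\label{ss:par}
Fix a representative $c$ of each class in $\C/\Z$. The essentially square-integrable representations attached to $c$ are the characters
\[ \chi_i^+(t)=|t|^c\,t^{-i},\qquad \chi_i^-=\chi_i^+\cdot\mathrm{sgn}\qquad(i\in\Z) \]
of $\GL_1(\R)$, and the representations $\delta_{i,j}$ $(i<j)$ of $\GL_2(\R)$ with infinitesimal character $(c-i,c-j)$. Irreducible representations $L(\m)$ correspond to finite multisets $\m$ of essentially square-integrable representations. All the vector spaces below are graded by $c$ and all maps respect this grading. We suppress $c$ from the notation.

A \emph{parameter} is a finite-dimensional space $V=V^+\oplus V^-$ with a finite increasing filtration $(V_k)_{k\in\Z}$. The filtration need not be compatible with the decomposition. Let $V(\chi_i^\pm)$ be a line of sign $\pm$ whose filtration jumps at $i$. Let $V(\delta_{i,j})=\C v^+\oplus\C v^-$, where $V_k$ is $0$ for $k<i$, is $\C(v^++v^-)$ for $i\le k<j$, and is the whole space for $k\ge j$. Every parameter is isomorphic to $V(\m)=\bigoplus_{\delta\in\m}V(\delta)$ for a unique $\m$.

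A linear map $u:V\to V'$ is \emph{even} if it preserves signs and \emph{odd} if it reverses them. It is \emph{filtered} if $uV_k\subset V'_k$ for all $k$, and \emph{lowering} if $uV_k\subset V'_{k-1}$ for all $k$. Put
\[ \sH(V,V')=\{\text{even filtered maps}\},\qquad \sX(V,V')=\{\text{odd lowering maps}\}. \]
A \emph{decorated parameter} is a pair $x=(V,\xi)$ with $\xi\in\sX(V,V)$. Two decorated parameters give a linear map
\[ \partial_{x,x'}:\sH(V,V')\longrightarrow\sX(V,V'),\qquad u\mapsto \xi'u-u\xi . \]
Let $\hom(\m,\n)$ and $\cok(\m,\n)$ be the dimensions of its kernel and cokernel, for a generic pair of decorations of $V(\m)$ and $V(\n)$. We call $\m$ and $L(\m)$ \emph{rigid} if $\partial_{x,x}$ is surjective for some decoration of $V(\m)$. Equivalently, $\mathrm{Aut}\,V(\m)$ has an open orbit on the space of decorations.

\subsection{Notion of integrals and derivatives}
In the terminology of \cite{CP}, the socle of $\pi\times\sigma$ is the \emph{right integral} of $\pi$ under $\sigma$. An irreducible $\tau$ with $\pi\hookrightarrow\tau\times\sigma$ is a \emph{right derivative} of $\pi$. By Frobenius reciprocity, this means that $\tau\boxtimes\sigma$ is a quotient of the normalized Jacquet module of $\pi$. Integrals will be computed as follows.

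\begin{algorithm}\label{alg}
Given $\m$ and $\n$, put $V=V(\m)$ and $V'=V(\n)$.

Step 1. (Decorate) Choose generic decorations $\xi$ of $V$ and $\xi'$ of $V'$.

Step 2. (Extend) Choose a generic element of the vector space of pairs $(e,\eta)$ of linear maps $V\to V'$ such that $\eta$ is odd and $\eta+\xi'e-e\xi$ is lowering.

Step 3. (Decompose) Filter $W=V'\oplus V$ by $W_k=\{(v'+ev,v): v'\in V'_k,\ v\in V_k\}$. Define $\m*\n$ by $W\cong V(\m*\n)$.
\end{algorithm}

\subsection{Main results}
Let $\nu=|\det|$. Write $\Lambda(\pi,\pi')$ for the order of the pole at $s=0$ of the standard intertwining operator $\nu^s\pi\times\pi'\to\pi'\times\nu^s\pi$.

\begin{theorem}\label{thm:main}
Let $\sigma=L(\fr)$ be rigid, and let $\pi=L(\m)$ be any irreducible representation.
\begin{enumerate}
\item We have $\soc(\pi\times\sigma)\cong L(\m*\fr)$ and $\soc(\sigma\times\pi)\cong L(\fr*\m)$. Each occurs once as a composition factor.
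\item We have $\Lambda(\sigma,\pi)=\hom(\fr,\m)$ and $\Lambda(\pi,\sigma)=\hom(\m,\fr)$.
\item The product $\pi\times\sigma$ is irreducible if and only if $\cok(\fr,\m)=\cok(\m,\fr)=0$.
\item Let $R$ and $x$ be generic decorated parameters on $V(\fr)$ and $V(\m)$, and let $u\in\ker\partial_{R,x}$ be generic. Then $\pi$ has a right derivative under $\sigma$ if and only if $u$ is injective on the graded pieces of the filtrations. In that case the derivative is unique, and its parameter is the cokernel of $u$.
\end{enumerate}
\end{theorem}

Every irreducible finite-dimensional representation is rigid, and so is every twist of an irreducible unitary representation by a character (Section \ref{s:app}). The next theorem needs no rigidity. It expresses the composition multiplicities of any product of irreducible representations as structure constants in type $D$.

\begin{theorem}\label{thm:ring}
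Fix $c$ and $w\ge3$. Let $\mathcal R$ be the Grothendieck ring of representations of the groups $\GL_n(\R)$ whose infinitesimal characters have entries in $\{c-1,\dots,c-w\}$. Let $U$ be a maximal unipotent subgroup of type $D_{w+1}$. There is an injective ring homomorphism $\mathcal R\to\C[U]$ taking standard representations to dual PBW monomials, and irreducible representations to dual canonical basis vectors. For finitely many $c$, the same holds with one factor of type $D_{w+1}$ for each $c$.
\end{theorem}

We do not determine the socle when both factors are non-rigid. Nor do we prove that irreducibility of $\sigma\times\sigma$ implies rigidity of $\sigma$.

\subsection{Methods of proofs}
We construct no functor to a $p$-adic or quiver category. Only the Grothendieck ring is transferred, and the socle is recovered from it by means of pole orders.
\begin{enumerate}
\item (The quiver, Section \ref{s:prelim}) Theorem \ref{thm:ring} follows from the multiplicity formula of Vogan and Adams--Barbasch--Vogan, once parameters are viewed as quiver representations. The relation between $\GL_p\times\GL_q$-orbits on flag varieties and quivers of type $D$ is known from Kinser--Rajchgot \cite{KR}.
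\item (Products with a rigid vector, Section \ref{s:geom}) We find the extreme term of such a product. The use of vanishing cycles with hyperbolic restriction follows \cite{Dr}, and Proposition \ref{prop:SS} is proved there in type $A$ by a different argument. Leading terms of Laurent expansions are used in the spirit of Kashiwara--Kim \cite{KK}.
\item (Intertwining operators, Section \ref{s:int}) We carry the arguments of Kang--Kashiwara--Kim--Oh \cite{KKKO15,KKKO18} and Lapid--M\'inguez \cite{LM18} over to real groups. For irreducible products, Archimedean $L$-factors identify the pole orders with quiver invariants. We reduce to that case by taking a high power of $\sigma$, a device also used in \cite{LM26,Dr}.
\end{enumerate}

\section{Preliminaries}\label{s:prelim}

\subsection{Langlands classification}
Representations are Casselman--Wallach representations, and subrepresentations are closed. Morphisms have closed image, and $\times$ is exact and associative. For an essentially square-integrable $\delta$, let $\mathrm e(\delta)\in\R$ be such that $\nu^{-\mathrm e(\delta)}\delta$ is unitary. The standard representation $I(\m)$ is the product of the members of $\m$ in non-increasing order of $\mathrm e$, and $L(\m)$ is its unique irreducible quotient. The Grothendieck ring is the polynomial ring on the classes of the $\delta$.

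Let $\phi$ be a semisimple representation of the Weil group $\C^\times\cup\mathbf j\C^\times$. Write $\phi(z)=z^{A}\bar z^{A'}$ and put $y=\exp(\pi\sqrt{-1}A)\phi(\mathbf j)$, as in \cite[Chapters 5 and 6]{ABV}. Let $V_k$ be the sum of the eigenspaces of $A$ with eigenvalues $c-i$, $i\le k$. Let $V^\pm$ be the eigenspace of $y$ with eigenvalue $\pm\exp(\pi\sqrt{-1}c)$. For the Langlands parameter of $L(\m)$ this gives $V(\m)$. Indeed, this is immediate for characters, and for $\delta_{i,j}$ the operator $y$ exchanges the two eigenlines of $A$.

Let $H^0(\phi)$ be the space of $y$-fixed vectors in the sum of the eigenspaces of $A$ with eigenvalues in $\Z_{\ge0}$. Twisting by $\nu^{-1}$ replaces $(A,y)$ by $(A-1,-y)$. Hence
\begin{equation}\label{eq:H0}
\sH(V,V')=H^0(\phi^\vee\otimes\phi'),\qquad \sX(V,V')=H^0(\phi^\vee\otimes\phi'\otimes\nu^{-1}).
\end{equation}
Write $\ord$ for the order of the pole at $s=0$. Then
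\begin{equation}\label{eq:L}
\dim H^0(\phi)=\ord L(s,\phi^\vee).
\end{equation}
It suffices to check this for irreducible $\phi$. Both sides are $1$ if $\phi$ is a character $t\mapsto t^k$ with $k\ge0$, or if $\phi$ is two-dimensional and both eigenvalues of $A$ lie in $\Z_{\ge0}$. Otherwise both sides are $0$.

\subsection{A quiver of type $D$}
Any given problem involves finitely many $c$, and after translating indices we may assume that all filtrations jump in $\{1,\dots,w\}$. Let $Q$ be the disjoint union, over these $c$, of copies of the quiver of type $D_{w+1}$ with arrows
\[ 1\to2\to\cdots\to w-1,\qquad w-1\to +,\qquad w-1\to - . \]
A parameter gives a representation of $Q$ on the spaces $V_1,\dots,V_{w-1},V^+,V^-$, using the inclusions and the two projections. Its morphisms are the even filtered maps. The representations so obtained are those for which the maps $V_k\to V_{k+1}$ and $V_{w-1}\to V^+\oplus V^-$ are injective. This condition is open, and it is preserved by extensions and direct summands. By Gabriel's theorem, the indecomposable parameters are the $V(\delta)$.

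An extension of $V$ by $V'$ is described by a linear map $e:V\to V'$, as in Step 3 of Algorithm \ref{alg}. Adding a filtered map to $e$ does not change the filtration, and adding an even map changes only the splitting. So $\Ext^1_Q(V,V')$ is the space of linear maps modulo even maps and filtered maps. The trace pairing gives a natural isomorphism
\begin{equation}\label{eq:ext}
\Ext^1_Q(V,V')^*\cong\sX(V',V).
\end{equation}

From now on, $\m,\n,\dots$ also denote arbitrary isomorphism classes of representations of $Q$, called \emph{types}, and $+$ denotes direct sum. Define the biadditive form
\[ \lambda(\m,\n)=\dim\Hom_Q(\m,\n)-\dim\Ext^1_Q(\n,\m). \]
Its matrix on the indecomposables is unitriangular for an order refining the Auslander--Reiten order, so $\lambda$ is \emph{nondegenerate}. If $\m$ and $\n$ have dimension vectors $\beta$ and $\gamma$, then $\lambda(\m,\n)+\lambda(\n,\m)$ is the symmetrized Euler form $(\beta,\gamma)$.

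\subsection{The preprojective algebra}
Let $E_\beta$ be the space of representations of dimension vector $\beta$, with its usual group action and its orbits $O_\m$. Let $\cN_\beta\subset E_\beta\times E_\beta^*$ be the union of the conormal bundles of the orbits. Its points are the modules of dimension vector $\beta$ over the preprojective algebra $\Pi$ of $Q$. Its irreducible components are the closures $C_\m$ of these conormal bundles.

Thus a $\Pi$-module is a pair $x=(a,\xi)$ with $\xi\in\Ext^1_Q(a,a)^*$, and its \emph{type} is that of $a$. The space $\Hom_\Pi(x,x')$ is the kernel of
\[ \partial_{x,x'}:\Hom_Q(a,a')\to\Ext^1_Q(a',a)^*,\qquad u\mapsto\big(e\mapsto\xi'(ue)-\xi(eu)\big). \]
By \eqref{eq:ext}, decorated parameters are exactly the $\Pi$-modules whose underlying representation of $Q$ is a parameter, and the two meanings of $\partial$ agree. We write $\hom(x,x')$ and $\ext(x,x')$ for the dimensions of $\Hom_\Pi$ and $\Ext^1_\Pi$. The same symbols, with types as arguments, denote the generic (minimal) values on the components. We use four known results.

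\begin{itemize}
\item[(P1)] \cite[Lemma 1]{CB} We have $\ext(x,x')=\hom(x,x')+\hom(x',x)-(\beta,\beta')$. Therefore
\[ \hom(\m,\n)=\lambda(\m,\n)+\cok(\m,\n),\qquad \ext(\m,\n)=\cok(\m,\n)+\cok(\n,\m), \]
and likewise for individual modules.
\item[(P2)] \cite[Theorem 2.2]{GLS06}, \cite[\S4]{AL} A module $R$ is \emph{rigid}, that is $\ext(R,R)=0$, if and only if its orbit is open in $\cN_\beta$. In particular, a rigid module is determined by its type. It lies in $\add T$ for a rigid module $T=T_1\oplus\dots\oplus T_N$ with pairwise non-isomorphic indecomposable summands, where $N$ is the number of positive roots. For such a \emph{complete} $T$, every $x$ with $\ext(T,x)=0$ lies in $\add T$.
\item[(P3)] \cite[Theorem 3.1, Proposition 5.1]{AL} Let $S\subset C_\m\times C_\n$ be a nonempty invariant open set on which $\ext$ is minimal. The middle terms of the sequences $0\to x'\to z\to x\to0$ with $(x,x')\in S$ form a dense subset of a component $C_{\m*\n}$. If $R$ is rigid of type $\fr$, then $\m\mapsto\m*\fr$ is injective. Its image consists of the components whose generic point has a submodule isomorphic to $R$, and the inverse is given by the generic cokernel.
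\item[(P4)] \cite[Theorem 1.1]{GLS07} For a word $\mathbf i$ in the vertices, let $\mathrm{Fl}_{\mathbf i}(x)$ be the variety of composition series of $x$ with successive factors $\mathbf i$. Put $\varrho_x(\mathbf i)=\chi(\mathrm{Fl}_{\mathbf i}(x))$. Then $\varrho_{x\oplus x'}$ is the shuffle product of $\varrho_x$ and $\varrho_{x'}$, and
\[ \ext(x,x')\,\varrho_{x\oplus x'}=\int_{\mathbb P\Ext^1(x,x')}\varrho_z\,d\chi+\int_{\mathbb P\Ext^1(x',x)}\varrho_z\,d\chi , \]
where $z$ is the middle term of the extension.
\end{itemize}
For parameters, the two meanings of $\m*\n$ agree. Indeed, Step 2 of Algorithm \ref{alg} says exactly that $\left(\begin{smallmatrix}\xi'&\eta\\0&\xi\end{smallmatrix}\right)$ is a decoration of $W$.

\subsection{The Grothendieck ring}
Let $\A$ be the complex vector space with basis $[\m]$, indexed by types, and with product $[\m][\n]=[\m+\n]$. Its homogeneous part $\A_\beta$ is dual to the space of invariant functions on $E_\beta$. The product is dual to restriction along $E_\beta\times E_\gamma\subset E_{\beta+\gamma}$.

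Let $\IC_\m$ be the intersection complex of $\overline O_\m$, placed so that it is $\C$ in degree $0$ on $O_\m$. Let $(b_\m)$ be the basis of $\A$ dual to the stalk Euler characteristic functions of the $\IC_\m$, so that
\begin{equation}\label{eq:b}
[\m]=\sum_\n\chi\big(\IC_\n|_{\m}\big)\,b_\n .
\end{equation}
Here $\IC_\n|_\m$ is the stalk at a point of $O_\m$. By Lusztig \cite{Lu90}, $\A$ is $\C[U]$, the $[\m]$ form a dual PBW basis, and the $b_\m$ form the dual canonical basis. Since \eqref{eq:b} is unitriangular for the closure order, $b_{\m+\n}$ has coefficient $1$ in $b_\m b_\n$.

Let $E^+\subset E_{\beta+\gamma}$ be the space of representations preserving the first summand. Let $\iota$ be its inclusion, $p:E^+\to E_\beta\times E_\gamma$ the projection, and $\Res=p_!\iota^*$. This is the hyperbolic restriction for the $\C^\times$-action that scales the first summand. On Euler characteristic functions it is restriction to $E_\beta\times E_\gamma$. By \cite[\S10]{Lu90} and \cite[\S4]{Lu91}, $\Res\IC_\n$ is a direct sum of even shifts of complexes $\IC_{\m_1}\boxtimes\IC_{\m_2}$. So the coefficient of $b_\n$ in $b_{\m_1}b_{\m_2}$ is the number of these summands. In particular, it is \emph{nonnegative}.

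\begin{proof}[Proof of Theorem \ref{thm:ring}]
For a fixed infinitesimal character of $\GL_n(\R)$, the geometric parameter space of \cite[Chapter 6]{ABV} classifies pairs consisting of $y$ and the filtration $(V_k)$. As a stack, it is the disjoint union over the signatures of $y$ of quotients of a partial flag variety by $\GL(V^+)\times\GL(V^-)$, with one factor for each $c$. This quotient is the open substack of parameters in the stack of representations of $Q$. Its stabilizers are connected.

The multiplicity formula of Vogan and Adams--Barbasch--Vogan \cite[Corollary 1.25]{ABV} therefore reads
\[ [I(\m):L(\n)]=\chi\big(\IC_\n|_\m\big), \]
where the right side is $0$ if the dimension vectors differ. If $\m$ is a parameter, then so is every $\n$ contributing to \eqref{eq:b}, by openness. Hence the injective ring homomorphism $I(\m)\mapsto[\m]$ takes $L(\m)$ to $b_\m$.
\end{proof}

\section{Products with a rigid vector}\label{s:geom}

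This section applies to any Dynkin quiver $Q$.

\subsection{Vanishing cycles}
Put $P_\m=\IC_\m[\dim O_\m]$. Its singular support $\Ss(P_\m)$ is a union of components of $\cN_\beta$, one of which is $C_\m$. For $\xi\in E_\beta^*$, let $\varphi_\xi$ be the vanishing cycle functor of the linear function $\xi$, normalized to preserve perversity. If $(a,\xi)\in\cN_\beta$, then $\xi(a)=0$, because $Q$ is a forest and so the nonzero multiples of $a$ lie in its orbit. We use the following standard facts.
\begin{itemize}
\item[(V1)] \cite{Ma1} If $P$ is perverse and $\xi(a)=0$, then $a$ lies in the closed support of $\varphi_\xi P$ if and only if $(a,\xi)\in\Ss(P)$.
\item[(V2)] \cite{Ma2} There is the Thom--Sebastiani isomorphism $\varphi_{\xi_1+\xi_2}(P_1\boxtimes P_2)\cong\varphi_{\xi_1}P_1\boxtimes\varphi_{\xi_2}P_2$ on $\{\xi_1=\xi_2=0\}$.
\item[(V3)] \cite{Na,Ri} Hyperbolic restriction commutes with the vanishing cycles of a $\C^\times$-invariant function. Thus $\varphi_{\xi_1+\xi_2}\Res P_\n\cong\Res\varphi_{\xi_1\oplus\xi_2}P_\n$.
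\end{itemize}

\begin{lemma}\label{lem:supp}
Suppose that $b_\n$ occurs in $b_{\m_1}b_{\m_2}$, and let $x_i\in\Ss(P_{\m_i})$. Then $x_1\oplus x_2\in\Ss(P_\n)$.
\end{lemma}
\begin{proof}
Write $x_i=(a_i,\xi_i)$. A shift of $P_{\m_1}\boxtimes P_{\m_2}$ is a summand of $\Res P_\n$. By (V1) and (V3), $(a_1,a_2)$ lies in the support of $\Res\varphi_{\xi_1\oplus\xi_2}P_\n$. The support of $\varphi_{\xi_1\oplus\xi_2}P_\n$ is closed and $\C^\times$-stable, and $p$ is the limit map for this action. So that support contains $a_1\oplus a_2$. Apply (V1) again.
\end{proof}

\subsection{Rigid modules in singular supports}

\begin{lemma}\label{lem:deg}
Let $x_1\oplus x_2$ be rigid. Then $\lambda(\m_1,\m_2)$ takes the same value for all $\m_1,\m_2$ with $x_i\in\Ss(P_{\m_i})$.
\end{lemma}
\begin{proof}
Let $\beta_i$ be the dimension vector of $x_i$, and put $\m=\m_1+\m_2$. We first locate $P_{\m_1}\boxtimes P_{\m_2}$ in $\Res P_\m$.

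Every extension degenerates to the direct sum. So if $(\m_1',\m_2')$ lies in the support of $\Res P_\m$, then $O_{\m_1'+\m_2'}\subset\overline O_\m$. Suppose also that $O_{\m_i}\subset\overline O_{\m_i'}$ for both $i$. Then $\m_1'+\m_2'=\m$. Semicontinuity of $\dim\Hom_Q(M,-)$ for all $M$ now forces $\m_i'=\m_i$. Thus $O_{\m_1}\times O_{\m_2}$ is open in the support.

Over a point of this orbit, the fibre of $p$ meets $\overline O_\m$ exactly in the split extensions. They form a vector space, contained in $O_\m$, of dimension $d=\beta_1\cdot\beta_2-\dim\Hom_Q(\m_2,\m_1)$. It follows that $(P_{\m_1}\boxtimes P_{\m_2})[k]$ is a summand of $\Res P_\m$, where
\begin{align*}
k&=\dim O_\m-\dim O_{\m_1}-\dim O_{\m_2}-2d\\
&=\dim\Hom_Q(\m_2,\m_1)-\dim\Hom_Q(\m_1,\m_2)=\langle\beta_2,\beta_1\rangle-\lambda(\m_1,\m_2)
\end{align*}
and $\langle\, ,\rangle$ is the Euler form. It remains to show that $x_1$ and $x_2$ determine $k$.

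Let $(a,\xi)$ be any rigid module, and put $Z(\xi)=\{a':(a',\xi)\in\cN\}$. This is a linear subspace. It contains the support of $\varphi_\xi P_\n$ for every $\n$, and the orbit of $a$ under the stabilizer of $\xi$ is open in it. On this orbit, $\varphi_\xi P_\n$ is therefore a local system in degree $-\dim Z(\xi)$. By (V1), it is nonzero exactly when $(a,\xi)\in\Ss(P_\n)$.

Apply this to $x_1$, to $x_2$ and to $(a,\xi)=x_1\oplus x_2$. By (V2), our summand contributes a nonzero space in degree $-\dim Z(\xi_1)-\dim Z(\xi_2)-k$ to the stalk of $\varphi_{\xi_1+\xi_2}\Res P_\m$ at $(a_1,a_2)$. By (V3), this stalk is the compactly supported cohomology of $\varphi_\xi P_\m$ on the affine space $Y=Z(\xi)\cap p^{-1}(a_1,a_2)$. The group $\C^\times$ fixes $\xi$ and contracts $Y$ to $a$, so $Y$ lies in the open orbit. Hence the stalk is concentrated in degree $2\dim Y-\dim Z(\xi)$. This determines $k$.
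\end{proof}

\begin{proposition}\label{prop:SS}
Let $R$ be rigid of type $\fr$. If $R\in\Ss(P_\n)$, then $\n=\fr$.
\end{proposition}
\begin{proof}
Choose a complete $T$ with $R\in\add T$, and let $\ft_j$ be the type of $T_j$. Lemma \ref{lem:deg}, applied to $R\oplus T_j$, gives $\lambda(\n,\ft_j)=\lambda(\fr,\ft_j)$ for all $j$. The $\ft_j$ are linearly independent, because a module in $\add T$ is determined by its type. There are $N$ of them, so they span the rational vector space generated by the indecomposable types. Since $\lambda$ is nondegenerate, $\n=\fr$.
\end{proof}

Fix a complete $T$ for the rest of this section. For $e\in\Z^N$, put $B^e=\prod_jb_{\ft_j}^{e_j}$ in the fraction field of $\A$. If all $e_j\ge0$, put $T^e=\bigoplus_j T_j^{e_j}$. Lemma \ref{lem:supp} and Proposition \ref{prop:SS} give
\begin{equation}\label{eq:mono}
B^e=b_{\sum e_j\ft_j}\qquad\text{whenever all }e_j\ge0 .
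\end{equation}
In particular, the $b_{\ft_j}$ are algebraically independent.

\subsection{Indices}
For a $\Pi$-module $x$, define vectors $h(x)=(\hom(T_j,x))_j$ and $h^*(x)=(\hom(x,T_j))_j$. By (P1), $h(T^e)=\Gamma e$, where $\Gamma=(\lambda(\ft_j,\ft_k))_{j,k}$ is invertible. Define
\[ \ind x=\Gamma^{-1}h(x),\qquad e\preceq e'\iff \Gamma e\le\Gamma e'\text{ in every coordinate}. \]
Let $\ind\m$ be the generic value of $\ind$ on $C_\m$.

The category $\add T$ contains the projective modules. So a right $\add T$-approximation of $x$ is surjective, and its kernel lies in $\add T$ by (P2). We obtain an exact sequence
\begin{equation}\label{eq:res}
0\to T^{e''}\to T^{e'}\to x\to0,\qquad \ind x=e'-e''\in\Z^N .
\end{equation}

\begin{lemma}\label{lem:ind}
The map $\m\mapsto\ind\m$ is injective. If $\ind\m=e$ has nonnegative entries, then $\m$ is the type of $T^e$.
\end{lemma}
\begin{proof}
Suppose $\ind\m=\ind\n$. Choose generic $x\in C_\m$ and $x'\in C_\n$, each lying on only one component. After adding split summands, we may use the same $e'$ and $e''$ in \eqref{eq:res} for both. The injections $T^{e''}\to T^{e'}$ form an irreducible variety, so their cokernels lie on a single component. Hence $\m=\n$. The second assertion follows because $T^e$ is generic of index $e$.
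\end{proof}

\subsection{Laurent expansions}

\begin{lemma}\label{lem:upper}
For every type $\m$, there is a finite expansion $b_\m=\sum_{e\preceq\ind\m}c_eB^e$ with $c_e\ge0$.
\end{lemma}
\begin{proof}
Take a generic $x\in C_\m$, put $f=(K,\dots,K)$ with $K\ge 0$, and let $z=T^f\oplus x$. Suppose that $b_\n$ occurs in $B^fb_\m$. By \eqref{eq:mono} and Lemma \ref{lem:supp}, $z$ lies on a component $C_{\n'}\subset\Ss(P_\n)$. Let $z'$ be a generic point of this component.

By semicontinuity, $h(z')\le h(z)$ and $h^*(z')\le h^*(z)$. By (P1),
\[ h_j(z')+h_j^*(z')\ge h_j(z)+h_j^*(z)-\ext(T_j,x). \]
Thus $0\le h_j(z)-h_j(z')\le\ext(T_j,x)$ for every $j$. So $\ind\n'-f\preceq\ind\m$, and $\ind\n'-f$ lies in a finite set independent of $K$.

For large $K$, the entries of $\ind\n'$ are therefore nonnegative, and $\n'$ is the type of $T^{\ind\n'}$ by Lemma \ref{lem:ind}. Proposition \ref{prop:SS} gives $\n=\n'$, and \eqref{eq:mono} gives $b_\n=B^{\ind\n'}$. Now divide the expansion of $B^fb_\m$ by $B^f$.
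\end{proof}

To see that the top term is present, we compare with the functions $\varrho_x$ of (P4). Let $\widetilde E_{\mathbf i}$ be the smooth variety of representations in $E_\beta$ with a stable complete flag of type $\mathbf i$. Let $q_{\mathbf i}:\widetilde E_{\mathbf i}\to E_\beta$ be the projection, which is proper. The Euler characteristic functions $1_{\mathbf i}$ of the complexes $q_{\mathbf i*}\C$ span the invariant functions on $E_\beta$ \cite{Lu90}.

\begin{lemma}\label{lem:rho}
For every $\Pi$-module $x$, there is an element $\rho_x\in\A$ with $\rho_x(1_{\mathbf i})=\varrho_x(\mathbf i)$ for all $\mathbf i$. It is a linear combination of the $b_\n$ with $x\in\Ss(P_\n)$.
\end{lemma}
\begin{proof}
Let $x=(a,\xi)$. For an equivariant complex $F$, consider the Lefschetz number of the monodromy on $(\varphi_\xi F)_a$. It is additive in triangles. As stabilizers are connected, it depends only on the Euler characteristic function of $F$. This defines $\rho_x\in\A$, and the last assertion follows from (V1).

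Take $F=q_{\mathbf i*}\C$. Apply proper base change, and decompose into generalized eigenspaces of the monodromy. Then $\rho_x(1_{\mathbf i})$ is the Euler integral over $q_{\mathbf i}^{-1}(a)$ of $1-L$, where $L$ is the Lefschetz number of the monodromy on the local Milnor fibre of $\xi\circ q_{\mathbf i}$. We have $L=1$ at a regular point, and $L=0$ at a critical point by A'Campo's theorem \cite{AC}.

The image of $dq_{\mathbf i}$ is the sum of the tangent space to the orbit of $a$ and the space of representations preserving the flag. The form $\xi$ kills the first space. It kills the second exactly when $\xi$ preserves the flag. So the critical points in $q_{\mathbf i}^{-1}(a)$ form $\mathrm{Fl}_{\mathbf i}(x)$.
\end{proof}

The restriction of $1_{\mathbf i}$ to direct sums is given by shuffles. Hence $\rho_{x\oplus x'}=\rho_x\rho_{x'}$, and the formula in (P4) holds for $\rho$. The element $\rho_{T_j}$ is a dual semicanonical basis vector \cite{GLS06}, so it is nonzero. By Proposition \ref{prop:SS}, it is a multiple of $b_{\ft_j}$. Thus $\widetilde B^e=\prod_j\rho_{T_j}^{e_j}$ is a nonzero multiple of $B^e$.

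\begin{lemma}\label{lem:lead}
For every $x$, we have $\rho_x\in\widetilde B^{\ind x}+\sum_{e\prec\ind x}\C\widetilde B^e$.
\end{lemma}
\begin{proof}
We use induction on $\ext(T,x)$. If it is zero, then $x\in\add T$ and the claim is clear. Otherwise choose $k$ with $d=\ext(T_k,x)>0$, and consider non-split sequences
\[ 0\to T_k\to z\to x\to0,\qquad 0\to x\to z'\to T_k\to0 . \]
Since $T$ is rigid, $h(z)=h(x\oplus T_k)$ and $h^*(z')=h^*(x\oplus T_k)$. Also $h^*(z)\le h^*(x\oplus T_k)$ and $h(z')\le h(x\oplus T_k)$, and both inequalities are strict in coordinate $k$. By (P1), the induction hypothesis applies to $z$ and to $z'$.

By (P4), $d\,\rho_x\rho_{T_k}$ is the sum of the integral of $\rho_z$ and the integral of $\rho_{z'}$, each over a projective space of Euler characteristic $d$. The first is $d\,\widetilde B^{\ind(x\oplus T_k)}$ plus lower terms. The second has only lower terms. Divide by $d\,\rho_{T_k}$.
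\end{proof}

\begin{proposition}\label{prop:top}
In Lemma \ref{lem:upper}, the coefficient $c_{\ind\m}$ is positive.
\end{proposition}
\begin{proof}
Send an element of $\A_\beta$ to its coefficients at the monomials $B^{\ind\n}$, where $\n$ runs over the types of dimension vector $\beta$. These monomials are distinct by Lemma \ref{lem:ind}. For generic $x_\m\in C_\m$, Lemma \ref{lem:lead} shows that the $\rho_{x_\m}$ are sent to the rows of a triangular matrix with nonzero diagonal. So this linear map is bijective. Its matrix on the basis $(b_\m)$ is triangular by Lemma \ref{lem:upper}, and hence has nonzero diagonal.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{thm:geom}
Let $\fr$ be the type of a rigid module $R$, let $\m$ be any type, and let $p\ge1$. Then $b_\fr^p=b_{p\fr}$, and the following hold.
\begin{enumerate}
\item If $b_\n$ occurs in $b_\fr^pb_\m$, then $\hom(\fr,\n)\le\hom(\fr,\m)+p\hom(\fr,\fr)$.
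\item The element $b_\n$ with $\n=\m*p\fr$ occurs, and equality holds for it.
\item If $p\ge\ext(\m,\fr)$, then $\ext(\fr,\m*p\fr)=0$.
\end{enumerate}
The same assertions hold with the arguments of $\hom$ and of $*$ interchanged.
\end{theorem}
\begin{proof}
Choose a complete $T$ with $R=T^f$. The first assertion is \eqref{eq:mono}. Put $e_0=\ind\m+pf$. By Lemma \ref{lem:upper} and Proposition \ref{prop:top}, all exponents in $b_\fr^pb_\m$ are $\preceq e_0$, and $e_0$ occurs. The structure constants and the Laurent coefficients are nonnegative, so there is no cancellation. Hence $\ind\n\preceq e_0$ for every $b_\n$ that occurs, with equality for one of them. This proves (1).

An extension $0\to R^p\to z\to x\to0$ has $h(z)=h(x)+p\,h(R)$. So $\ind(\m*p\fr)=e_0$ by (P3), and Lemma \ref{lem:ind} gives (2).

For (3), take $x$ generic, and choose the extension so that its $p$ components span $\Ext^1_\Pi(x,R)$. Then $\Hom_\Pi(R^p,R)\to\Ext^1_\Pi(x,R)$ is surjective, so $\ext(z,R)=0$. Since $z\in C_{\m*p\fr}$, the generic value is zero too.

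For the last sentence, exchange $h$ and $h^*$ throughout. The algebra $\Pi$ is self-injective, so \eqref{eq:res} may be replaced by a sequence $0\to x\to T^{e'}\to T^{e''}\to0$.
\end{proof}

\section{Intertwining operators}\label{s:int}

All representations in this section are subquotients of principal series. We use the standard operators
\[ J_{\pi,\pi'}(s):\nu^s\pi\times\pi'\longrightarrow\pi'\times\nu^s\pi . \]
They are defined by convergent integrals for $\mathrm{Re}\,s\gg0$. In the compact picture they continue meromorphically as continuous operators, and they are not identically zero \cite{VW}. They are functorial in $\pi$ and $\pi'$, and
\[ J_{\sigma,\pi\times\pi'}(s)=(1\times J_{\sigma,\pi'}(s))\circ(J_{\sigma,\pi}(s)\times1), \]
with a similar formula in the first variable. Let $r_{\pi,\pi'}:\pi\times\pi'\to\pi'\times\pi$ be the leading Laurent coefficient at $s=0$. It is a nonzero morphism. By functoriality, $\Lambda(\sigma,\pi')\le\Lambda(\sigma,\pi)$ for every subquotient $\pi'$ of $\pi$.

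\subsection{Subrepresentations of a triple product}
The following is a real version of a lemma in \cite{KKKO15} and \cite[\S2]{LM18}.

\begin{lemma}\label{lem:sub}
Let $\pi_1,\pi_3$ be nonzero and let $\pi_2$ be irreducible. Let $X\subset\pi_1\times\pi_2$ and $0\ne Y\subset\pi_2\times\pi_3$ be subrepresentations such that $\pi_1\times Y\subset X\times\pi_3$. Then $X=\pi_1\times\pi_2$.
\end{lemma}
\begin{proof}
Let $\pi_i$ be a representation of $\GL_{n_i}(\R)$. Realize the triple product on functions with values in $\pi_1\widehat\otimes\pi_2\widehat\otimes\pi_3$. Let $\ell$ be a continuous linear form on $\pi_3$. Restricting a function to $\GL_{n_1+n_2}(\R)$, applying $\ell$ and correcting by the modulus character defines a map $\pi_1\times\pi_2\times\pi_3\to\pi_1\times\pi_2$. It takes $X\times\pi_3$ into $X$. Choose $y\in Y$ and $\ell$ with $v_2=(1\otimes\ell)(y(1))\ne0$.

Let $\bar U$ and $\bar U'\subset\bar U$ be the lower block unipotent groups of types $(n_1,n_2+n_3)$ and $(n_1,n_2)$. For $v_1\in\pi_1$ and $\psi\in C_c^\infty(\bar U)$, take the element of $\pi_1\times Y$ that is supported in the open cell and equals $\psi\otimes v_1\otimes y$ on $\bar U$. In both groups, the open cell is defined by invertibility of the lower right block. So the image of this element in $X$ is supported in the open cell, and equals $\psi\otimes v_1\otimes v_2$ on $\bar U'$.

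The restriction $\psi|_{\bar U'}$ and the vector $v_1$ are arbitrary. Translate by $\GL_{n_2}(\R)$, and use the irreducibility of $\pi_2$ and the closedness of $X$. It follows that $X$ contains every section compactly supported in the open cell. Translates of this cell cover the Grassmannian, so a partition of unity finishes the proof.
\end{proof}

\subsection{Socles and pole orders}

\begin{proposition}\label{prop:soc}
Suppose that $\sigma\times\sigma$ and $\pi$ are irreducible. Let $\tau$ be the image of $r_{\sigma,\pi}$ and let $K$ be its kernel.
\begin{enumerate}
\item The representation $\tau$ is the unique irreducible subrepresentation of $\pi\times\sigma$.
\item We have $\Lambda(\sigma,\tau)=\Lambda(\sigma,\sigma)+\Lambda(\sigma,\pi)$, and $\Lambda(\sigma,S)<\Lambda(\sigma,\tau)$ for every composition factor $S$ of $K$.
\end{enumerate}
Likewise, $\tau'=\mathrm{im}\,r_{\pi,\sigma}$ is the unique irreducible subrepresentation of $\sigma\times\pi$. It satisfies $\Lambda(\tau',\sigma)=\Lambda(\sigma,\sigma)+\Lambda(\pi,\sigma)$, and $\Lambda(-,\sigma)$ is strictly smaller on the remaining composition factors.
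\end{proposition}
\begin{proof}
By Schur's lemma, $r_{\sigma,\sigma}$ is a nonzero scalar. Put $r=r_{\sigma,\pi}$ and $l=\Lambda(\sigma,\sigma)+\Lambda(\sigma,\pi)$.

(1) The coefficient of $s^{-l}$ in $J_{\sigma,\pi\times\sigma}(s)$ is a nonzero multiple of $r\times1$. Let $Y\subset\pi\times\sigma$ be a nonzero subrepresentation. By functoriality, $r\times 1$ maps $\sigma\times Y$ into $Y\times\sigma$. Thus $\sigma\times Y\subset r^{-1}(Y)\times\sigma$. Lemma \ref{lem:sub} gives $r^{-1}(Y)=\sigma\times\pi$, that is, $\tau\subset Y$.

(2) The coefficient of $s^{-l}$ in $J_{\sigma,\sigma\times\pi}(s)$ is a nonzero multiple of $1\times r$. It kills $\sigma\times K$, so $\Lambda(\sigma,S)<l$. Its image is $\sigma\times\tau$, which is not contained in $K\times\sigma$, by Lemma \ref{lem:sub}. So the induced coefficient for $(\sigma\times\pi)/K\cong\tau$ is nonzero.

The last assertions follow by applying $g\mapsto w_0\,{}^tg^{-1}w_0$, where $w_0$ is the antidiagonal permutation matrix. This automorphism reverses the order of products.
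\end{proof}

\subsection{Comparison with the quiver}

\begin{lemma}\label{lem:norm}
Let $\sigma=L(\m)$ and $\pi=L(\n)$, where $\m$ and $\n$ have dimension vectors $\beta$ and $\gamma$.
\begin{enumerate}
\item The composite $J_{\pi,\sigma}(-s)J_{\sigma,\pi}(s)$ is a scalar function with pole order $(\beta,\gamma)$ at $0$.
\item If $\sigma\times\pi$ is irreducible, then $\Lambda(\sigma,\pi)=\lambda(\m,\n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For essentially square-integrable $\delta,\delta'$, put
\[ M_{\delta,\delta'}(s)=\frac{L(s+1,\delta\times\delta'^\vee)}{L(s,\delta\times\delta'^\vee)}\,J_{\delta,\delta'}(s). \]
We use two properties of this normalization \cite[Theorem 2.1 and \S3]{Ar}. First, $M_{\delta',\delta}(-s)M_{\delta,\delta'}(s)$ is a nonzero constant. Second, if $\mathrm e(\delta)\ge\mathrm e(\delta')$, then $M_{\delta,\delta'}(s)$ is holomorphic at $0$, and the image of $M_{\delta,\delta'}(0)$ is the Langlands quotient $L(\delta+\delta')$. By \eqref{eq:H0}, \eqref{eq:L} and \eqref{eq:ext},
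\[ \ord\frac{L(s,\delta\times\delta'^\vee)}{L(s+1,\delta\times\delta'^\vee)}=\dim\sH(V(\delta),V(\delta'))-\dim\sX(V(\delta),V(\delta'))=\lambda(\delta,\delta'). \]
The operator $J_{I(\m),I(\n)}(s)$ is a composite of operators $1\times J_{\delta,\delta'}(s)\times1$, one for each pair $\delta\in\m$, $\delta'\in\n$. It induces $J_{\sigma,\pi}(s)$. This proves (1).

For (2), let $\kappa$ be a minimal type of $I(\m+\n)$ under the orthogonal group. It occurs once in $I(\m+\n)$, and it belongs to $L(\m+\n)$ \cite{Vo86}. Reordering the factors, or twisting them by powers of $\nu$, does not change the restriction to the orthogonal group. So each $1\times M_{\delta,\delta'}(s)\times1$ acts between the one-dimensional multiplicity spaces of $\kappa$ by a meromorphic scalar.

If $\mathrm e(\delta)\ge\mathrm e(\delta')$, this scalar is holomorphic and nonzero at $0$. Indeed, the image at $0$ is a product of $L(\delta+\delta')$ with the other factors, and this product contains $L(\m+\n)$. For the opposite inequality, the same holds by inversion. Hence $J_{\sigma,\pi}(s)$ has pole order $\lambda(\m,\n)$ on the $\kappa$-isotypic part of $\sigma\times\pi$. If $\sigma\times\pi$ is irreducible, then $r_{\sigma,\pi}$ is injective, so this order is $\Lambda(\sigma,\pi)$.
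\end{proof}

With the same notation, put
\[ d(\sigma,\pi)=\Lambda(\sigma,\pi)+\Lambda(\pi,\sigma)-(\beta,\gamma). \]
By Lemma \ref{lem:norm}(1), this integer is nonnegative. The composite of $r_{\sigma,\pi}$ and $r_{\pi,\sigma}$, in either order, is a nonzero scalar if $d(\sigma,\pi)=0$, and is zero otherwise.

\begin{lemma}\label{lem:d}
Suppose that $\sigma\times\sigma$ and $\pi$ are irreducible. Then $\sigma\times\pi$ is irreducible if and only if $d(\sigma,\pi)=0$. If $p\ge d(\sigma,\pi)$, then $\sigma\times S$ is irreducible for every composition factor $S$ of $\sigma^{\times p}\times\pi$.
\end{lemma}
\begin{proof}
If $\sigma\times\pi$ is irreducible, then both leading coefficients are isomorphisms, so $d(\sigma,\pi)=0$. Conversely, if $d(\sigma,\pi)=0$, then $r_{\sigma,\pi}$ is injective, and its image is irreducible by Proposition \ref{prop:soc}. In particular, $d(\sigma,\sigma)=0$.

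Let $S$ be a composition factor of $\sigma\times\pi$. Its dimension vector is $\beta+\gamma$ by Theorem \ref{thm:ring}. Proposition \ref{prop:soc} gives $d(\sigma,S)\le d(\sigma,\pi)$, with equality only if $S\cong\tau\cong\tau'$. If $d(\sigma,\pi)>0$, then $\tau'\subset K$, so $\tau'\not\cong\tau$ and the inequality is strict. The second assertion follows by induction on $p$.
\end{proof}

\subsection{Main result}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorems \ref{thm:ring} and \ref{thm:geom}, $\sigma\times\sigma$ is irreducible. Lemma \ref{lem:norm} and (P1) give $\Lambda(\sigma,\sigma)=\lambda(\fr,\fr)=\hom(\fr,\fr)$.

We begin with (2). Choose $p\ge1$ at least as large as $d(\sigma,\pi)$ and $\ext(\m,\fr)$. We compute in two ways the maximum of $\Lambda(\sigma,L(\n))$ over the composition factors $L(\n)$ of $\sigma^{\times p}\times\pi$. By repeated use of Proposition \ref{prop:soc}(2), it equals
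\[ \Lambda(\sigma,\pi)+p\hom(\fr,\fr). \]
On the other hand, the $L(\n)$ correspond to the $b_\n$ occurring in $b_\fr^pb_\m$. For each of them, Lemmas \ref{lem:d} and \ref{lem:norm}(2), (P1) and Theorem \ref{thm:geom}(1) give
\[ \Lambda(\sigma,L(\n))=\lambda(\fr,\n)\le\hom(\fr,\n)\le\hom(\fr,\m)+p\hom(\fr,\fr). \]
By Theorem \ref{thm:geom}(2) and (3), $\n=\m*p\fr$ occurs, and both inequalities are equalities for it. Hence $\Lambda(\sigma,\pi)=\hom(\fr,\m)$. The other formula follows in the same way from the mirror statements.

By (2) and (P1), we have $d(\sigma,\pi)=\ext(\fr,\m)=\cok(\fr,\m)+\cok(\m,\fr)$. So Lemma \ref{lem:d} gives (3).

By Theorem \ref{thm:geom}(2), $L(\m*\fr)$ is a composition factor of $\sigma\times\pi$. Applying (2) to it gives
\[ \Lambda(\sigma,L(\m*\fr))=\hom(\fr,\m*\fr)=\Lambda(\sigma,\pi)+\Lambda(\sigma,\sigma). \]
By Proposition \ref{prop:soc}, it is the socle of $\pi\times\sigma$ and it occurs once. The other socle is treated symmetrically. This proves (1).

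Finally, (1) shows that $\pi\hookrightarrow L(\n)\times\sigma$ if and only if $\m=\n*\fr$. By (P3), there is at most one such type $\n$. It exists exactly when the generic map $u:R\to x$ is injective, and it is then the type of the cokernel. This cokernel is a parameter exactly when $u$ is injective on the graded pieces. This proves (4).
\end{proof}

\begin{example}
Let $\pi=L(\chi_1^++\chi_2^-)$, which is a character of $\GL_2(\R)$, and let $\sigma=\chi_3^+$. Choose a basis $v_1,v_2$ of the parameter of $\pi$ with $\xi v_2=v_1$, and a basis $v'$ of $V(\sigma)$. In Step 2 of Algorithm \ref{alg}, the pair given by $ev_1=0$, $ev_2=v'$ and $\eta=0$ represents the generic extension. Then $W_1=\langle v_1\rangle$ and $W_2=\langle v_1,v_2+v'\rangle$. Thus $\soc(\pi\times\sigma)=L(\chi_1^++\delta_{2,3})$.
\end{example}

\section{Applications}\label{s:app}

\subsection{Speh representations and unitary representations}
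For an essentially square-integrable $\delta$ and $k\ge1$, let $\mathrm{Sp}(\delta,k)$ be the Langlands quotient of $\nu^{(k-1)/2}\delta\times\dots\times\nu^{-(k-1)/2}\delta$. When $\delta$ is a character, this is $\delta\circ\det$. The following criterion may be compared with the sufficient condition in \cite{MW}, and with \cite{HL,Go} for characters.

\begin{corollary}
Every $\mathrm{Sp}(\delta,k)$ is rigid. Let $\sigma=\mathrm{Sp}(\delta,k)$ and $\sigma'=\mathrm{Sp}(\delta',k')$, and let $t$ run in integer steps from $|k-k'|/2$ to $(k+k')/2-1$. Then
\[ \Lambda(\sigma,\sigma')=\ord\prod_tL(s-t,\delta\times\delta'^\vee). \]
The product $\sigma\times\sigma'$ is irreducible if and only if $L(t+1,\delta\times\delta'^\vee)$ and $L(t+1,\delta'\times\delta^\vee)$ are finite for all $t$.
\end{corollary}
\begin{proof}
Let $\phi,\phi'$ be the Langlands parameters of $\delta,\delta'$, and put $\psi=\phi^\vee\otimes\phi'$. Realize the Langlands parameter of $\sigma$ on $\phi\otimes\Sym^{k-1}\C^2$, and decorate it by the raising operator of $\mathfrak{sl}_2$. Do the same for $\sigma'$. The space of linear maps between the two is $\bigoplus_t\psi\otimes\Sym^{2t}\C^2$, and $u\mapsto\xi'u-u\xi$ is the raising operator on it.

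View this operator as a morphism of semisimple representations of the Weil group, with target twisted by $\nu^{-1}$. Its kernel is $\bigoplus_t\psi\nu^{t}$ and its cokernel is $\bigoplus_t\psi\nu^{-t-1}$. By \eqref{eq:H0} and \eqref{eq:L}, the kernel and cokernel of $\partial$ have dimensions
\[ \ord\prod_tL(s-t,\delta\times\delta'^\vee)\qquad\text{and}\qquad\ord\prod_tL(s+t+1,\delta\times\delta'^\vee). \]
If $\sigma=\sigma'$, the second number is zero, because $\phi\otimes\phi^\vee$ is bounded. So the chosen decorations are rigid, hence generic. Apply Theorem \ref{thm:main}.
\end{proof}

\begin{corollary}
Every twist of an irreducible unitary representation of $\GL_n(\R)$ by a character is rigid.
\end{corollary}
\begin{proof}
By Vogan's classification \cite{Vo86}, such a representation is an irreducible product of representations $\mathrm{Sp}(\delta,k)$. The product of any two of the factors is then irreducible. By Theorem \ref{thm:main}(3), the direct sum of their rigid decorated parameters is rigid.
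\end{proof}

\subsection{Finite-dimensional representations}
The irreducible finite-dimensional representations of $\GL_k(\R)$ are the representations
\[ F(I,\epsilon)=L(\chi_{i_1}^{\epsilon}+\chi_{i_2}^{-\epsilon}+\chi_{i_3}^{\epsilon}+\cdots),\qquad I=\{i_1<\dots<i_k\},\quad \epsilon=\pm1 . \]
Let $F=F(I,\epsilon)$ and $F'=F(I',\epsilon')$ be attached to the same $c$, with $|I|=k$ and $|I'|=k'$. Let $n(F,F')$ be the number of integers $t$ with $\max(0,k-k')\le t<k$ such that
\[ (-1)^t\epsilon=\epsilon'\qquad\text{and}\qquad i'_j\le i_{t+j}\quad(1\le j\le k-t). \]

\begin{corollary}
The representation $F$ is rigid, and $\Lambda(F,F')=n(F,F')$. The product $F\times F'$ is irreducible if and only if
\[ n(F,F')+n(F',F)=|I\cap I'|+\begin{cases}\epsilon\epsilon'&\text{if $k$ and $k'$ are odd,}\\0&\text{otherwise.}\end{cases} \]
\end{corollary}
\begin{proof}
Let $v_j$ span the $j$-th summand of the parameter of $F$, and decorate by $\xi v_j=v_{j-1}$. Do the same for $F'$. The linear maps commuting with the decorations have a basis $u_t:v_{t+j}\mapsto v'_j$, with $t$ in the stated range. Distinct $u_t$ involve distinct matrix entries, and the two displayed conditions say that $u_t$ is even and filtered. So $\dim\ker\partial=n(F,F')$.

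The symmetrized Euler form of $V(\chi_i^\alpha)$ and $V(\chi_j^{\alpha'})$ is $\alpha\alpha'+1$ if $i=j$, and $\alpha\alpha'$ otherwise. Thus the right side of the criterion is the symmetrized Euler form of the two parameters. For $F=F'$, both sides equal $2\lceil k/2\rceil$, so $F$ is rigid by (P1). Apply Theorem \ref{thm:main} and (P1).
\end{proof}

\subsection{Products with a character of $\R^\times$}
The last criterion is a real counterpart of the matching criteria of \cite{LM16}. For an essentially square-integrable $\delta$, let $i(\delta)\le j(\delta)$ be the first and last jumps of $V(\delta)$. Write $\delta\prec\delta'$ if the two are attached to the same $c$, satisfy $i(\delta)<i(\delta')$ and $j(\delta)<j(\delta')$, and are not both characters of the same sign. Inspection shows that $\sX(V(\delta'),V(\delta))\ne0$ if and only if $\delta\prec\delta'$.

\begin{corollary}
Let $\chi=\chi_k^\epsilon$, and let $\m$ be any multiset. Let $\m'$ consist of the members of $\m$ attached to the same $c$ as $\chi$, omitting the characters of sign $-\epsilon$. Then $\chi\times L(\m)$ is irreducible if and only if there are injective maps
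\begin{align*}
f&:\{\delta\in\m:\delta\prec\chi\}\to\{\delta\in\m':j(\delta)\le k\},&&\text{with }\delta\prec f(\delta),\\
g&:\{\delta\in\m:\chi\prec\delta\}\to\{\delta\in\m':i(\delta)\ge k\},&&\text{with }g(\delta)\prec\delta .
\end{align*}
\end{corollary}
\begin{proof}
Let $V$ be the part of $V(\m)$ attached to $c$. The map $\partial$ for $(\chi,\m)$ is
\[ \xi:V_k\cap V^\epsilon\longrightarrow V_{k-1}\cap V^{-\epsilon}. \]
Its source has a basis indexed by the target of $f$, and its target has a basis indexed by the source of $f$. The entry from $\delta'$ to $\delta$ is a linear form on the summand $\sX(V(\delta'),V(\delta))$ of the space of decorations. This form is nonzero exactly when $\delta\prec\delta'$. So the nonzero entries are independent variables, and the generic map is surjective if and only if $f$ exists. Applying the same argument to linear forms on $V$ shows that $\cok(\m,\chi)=0$ if and only if $g$ exists. Now use Theorem \ref{thm:main}(3).
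\end{proof}

\begin{thebibliography}{KKKO18}
\bibitem[AC]{AC} N. A'Campo, \emph{Le nombre de Lefschetz d'une monodromie}, Indag. Math. 35 (1973).
\bibitem[ABV]{ABV} J. Adams, D. Barbasch and D. Vogan, \emph{The Langlands classification and irreducible characters for real reductive groups}, Progr. Math. 104, Birkh\"auser, 1992.
\bibitem[AL]{AL} A. Aizenbud and E. Lapid, \emph{A binary operation on irreducible components of Lusztig's nilpotent varieties I}, Pure Appl. Math. Q. (2025); arXiv:2103.12027.
\bibitem[Ar]{Ar} J. Arthur, \emph{Intertwining operators and residues I. Weighted characters}, J. Funct. Anal. 84 (1989).
\bibitem[CP]{CP} K. Y. Chan and B. Pattanayak, \emph{Algorithms for parabolic inductions and Jacquet modules in $\GL_n$}, arXiv preprint (2025).
\bibitem[CW]{CW} K. Y. Chan and K. D. Wong, \emph{On the Lefschetz principle for $\GL(n,\C)$ and $\GL(m,\mathbb Q_p)$}, arXiv:2305.15766.
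\bibitem[CT]{CT} D. Ciubotaru and P. Trapa, \emph{Duality for $\GL(n,\R)$, $\GL(n,\mathbb Q_p)$, and the degenerate affine Hecke algebra for $\mathfrak{gl}(n)$}, Amer. J. Math. 134 (2012).
\bibitem[CB]{CB} W. Crawley-Boevey, \emph{On the exceptional fibres of Kleinian singularities}, Amer. J. Math. 122 (2000).
\bibitem[Dr]{Dr} J. Droschl, \emph{Socle formulas and pole orders in type A via vanishing cycles}, arXiv:2612.02107.
\bibitem[GLS06]{GLS06} C. Geiss, B. Leclerc and J. Schr\"oer, \emph{Rigid modules over preprojective algebras}, Invent. Math. 165 (2006).
\bibitem[GLS07]{GLS07} C. Geiss, B. Leclerc and J. Schr\"oer, \emph{Semicanonical bases and preprojective algebras II: a multiplication formula}, Compos. Math. 143 (2007).
\bibitem[Go]{Go} D. Gourevitch, \emph{Composition series for degenerate principal series of $\GL(n)$}, C. R. Math. Acad. Sci. Soc. R. Can. 39 (2017).
\bibitem[HL]{HL} R. Howe and S. T. Lee, \emph{Degenerate principal series representations of $\GL_n(\C)$ and $\GL_n(\R)$}, J. Funct. Anal. 166 (1999).
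\bibitem[KKKO15]{KKKO15} S.-J. Kang, M. Kashiwara, M. Kim and S.-j. Oh, \emph{Simplicity of heads and socles of tensor products}, Compos. Math. 151 (2015).
\bibitem[KKKO18]{KKKO18} S.-J. Kang, M. Kashiwara, M. Kim and S.-j. Oh, \emph{Monoidal categorification of cluster algebras}, J. Amer. Math. Soc. 31 (2018).
\bibitem[KK]{KK} M. Kashiwara and M. Kim, \emph{Laurent phenomenon and simple modules of quiver Hecke algebras}, Compos. Math. 155 (2019).
\bibitem[KR]{KR} R. Kinser and J. Rajchgot, \emph{Type D quiver representation varieties, double Grassmannians, and symmetric varieties}, Adv. Math. 376 (2021).
\bibitem[LM16]{LM16} E. Lapid and A. M\'inguez, \emph{On parabolic induction on inner forms of the general linear group over a non-archimedean local field}, Selecta Math. 22 (2016).
\bibitem[LM18]{LM18} E. Lapid and A. M\'inguez, \emph{Geometric conditions for $\square$-irreducibility of certain representations of the general linear group over a non-archimedean local field}, Adv. Math. 339 (2018).
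\bibitem[LM25]{LM25} E. Lapid and A. M\'inguez, \emph{A binary operation on irreducible components of Lusztig's nilpotent varieties II}, Pure Appl. Math. Q. (2025); arXiv:2111.05162.
\bibitem[LM26]{LM26} E. Lapid and A. M\'inguez, \emph{Socle formulas for rigid irreducible components of Lusztig's nilpotent varieties in type $A$}, arXiv:2610.26764.
\bibitem[Lu90]{Lu90} G. Lusztig, \emph{Canonical bases arising from quantized enveloping algebras}, J. Amer. Math. Soc. 3 (1990).
\bibitem[Lu91]{Lu91} G. Lusztig, \emph{Quivers, perverse sheaves, and quantized enveloping algebras}, J. Amer. Math. Soc. 4 (1991).
\bibitem[Ma1]{Ma1} D. Massey, \emph{A little microlocal Morse theory}, Math. Ann. 321 (2001).
\bibitem[Ma2]{Ma2} D. Massey, \emph{The Sebastiani--Thom isomorphism in the derived category}, Compos. Math. 125 (2001).
\bibitem[MW]{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).
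\bibitem[Na]{Na} H. Nakajima, \emph{Lectures on perverse sheaves on instanton moduli spaces}, IAS/Park City Math. Ser. 24 (2017).
\bibitem[Ri]{Ri} T. Richarz, \emph{Spaces with $\mathbb G_m$-action, hyperbolic localization and nearby cycles}, J. Algebraic Geom. 28 (2019).
\bibitem[Sp]{Sp} B. Speh, \emph{Some results on principal series for $\GL(n,\R)$}, Ph.D. thesis, MIT, 1977.
\bibitem[Vo86]{Vo86} D. Vogan, \emph{The unitary dual of $\GL(n)$ over an Archimedean field}, Invent. Math. 83 (1986).
\bibitem[VW]{VW} D. Vogan and N. Wallach, \emph{Intertwining operators for real reductive groups}, Adv. Math. 82 (1990).
\end{thebibliography}
\end{document}
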